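\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark.} }
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\A{\mathbb A}
\def\OC{\mathcal O}\def\GC{\mathcal G}\def\RC{\mathcal R}\def\EC{\mathcal E}\def\PC{\mathcal P}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\af{\mathfrak a}\def\uf{\mathfrak u}
\def\tf{\mathfrak t}\def\P{\mathfrak P}\def\q{\mathfrak q}
\def\rb{\bar\rho}\def\tX{\widetilde X}\def\tG{\widetilde G}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

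\title{Level lowering over CM fields and Fermat's equation over $\Q(i)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $GL_n$ over a CM field, cohomological in
weight $0$ and not assumed to be conjugate self-dual. Under hypotheses on the field and on
the residual image, we show that its Hecke eigenvalues modulo $l$ occur, possibly on a
torsion class, at the level predicted by the set of places where the residual
representation ramifies. For $n=2$ this includes removing the places above $l$. We deduce,
without assuming Serre's conjecture, that Fermat's last theorem holds for all large prime
exponents over $\Q(i)$, over infinitely many other imaginary quadratic fields, and over
every $\Q(\zeta_{2^m})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a CM field, $F^+$ its maximal totally real subfield and $d=[F^+:\Q]$. Consider
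a cuspidal regular algebraic representation $\pi$ of $GL_n(\A_F)$ of weight $0$, with
$n\ge 2$. Given a prime $l$ and an isomorphism $\overline\Q_l\simeq\mathbb C$, we denote by
$$\rb:G_F\longrightarrow GL_n(\overline\F_l)$$
the semisimplified reduction of its Galois representation \cite{HLTT,Sc}. For $I$ an open
compact subgroup of $GL_n(\A_F^\infty)$, let $X_I$ be the locally symmetric space of level
$I$. We say that $\rb$ \emph{has level $I$} if it is the representation attached in
\cite{Sc} to a system of Hecke eigenvalues in $H^*(X_I,\overline\F_l)$. Such a system need
not lift to characteristic zero. For a finite set $S_0$ of places of $F^+$, let $I_0(S_0)$
be the group which is Iwahori above $S_0$ and $GL_n(\OC_{F_w})$ at the other places $w$.

\medskip
\noindent\textbf{Main assumptions}:
\begin{itemize}
\item[(H1)] \textit{$F$ is Galois over $\Q$, contains an imaginary quadratic field, and is
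unramified over $F^+$ at all finite places. The prime $l>n^2+1$ is unramified in $F$, and
$F^+$ has an even number of places above $l$.}
\item[(H2)] \textit{$SL_n(k_0)\subset\rb(G_F)\subset\overline\F_l^\times GL_n(k_0)$ for
some finite field $k_0$.}
\item[(H3)] \textit{$S_0$ is a finite set of finite places of $F^+$, prime to $l$ and split
in $F$. The representation $\rb$ is unramified outside $S_0$ and $l$, and inertia above
$S_0$ acts unipotently.}
\item[(H4)] \textit{At each $w\mid l$, $\rb$ is Fontaine--Laffaille with weights
$0,\dots,n-1$. Moreover $\pi_w$ is unramified if $n>2$, and has Iwahori-fixed vectors if
$n=2$.}
\end{itemize}

\rem The parity condition in (H1) holds for every unramified $l$ when $F^+$ contains a
biquadratic field. Nothing is asked of $\pi$ away from $l$. The places to be removed may be
split or inert in $F/F^+$, and their norms modulo $l$ are arbitrary.

\medskip
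\noindent\textbf{Main results}:

\begin{thmA}[Level lowering]
Under \textup{(H1)--(H4)}, the representation $\rb$ has level $I_0(S_0)$.
\end{thmA}

\begin{thmB}[Fermat's equation]
Let $K$ be a CM field, Galois over $\Q$, in which $2$ is totally ramified and such that
$\OC_K[1/2]$ has odd class number. Then for every sufficiently large prime $l$, the equation
$a^l+b^l+c^l=0$ has no solution in $K$ with $abc\neq0$.
\end{thmB}

By Weber's theorem and genus theory, theorem B applies to
\begin{itemize}
\item $\Q(i)$, $\Q(\sqrt{-2})$ and all the cyclotomic fields $\Q(\zeta_{2^m})$, $m\ge2$;
\item $\Q(\sqrt{-p})$ for primes $p\equiv5\bmod 8$, and $\Q(\sqrt{-2p})$ for primes
$p\equiv\pm3\bmod 8$.
\end{itemize}

Over $\Q$, level lowering is due to Mazur and Ribet \cite{Ri}. Mazur's principle was
extended to unitary Shimura varieties by Helm \cite{He}, Boyer \cite{Bo} and Fu \cite{Fu}.
For conjugate self-dual representations with large image, the level can also be lowered by
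the method of Khare--Wintenberger, cf.\ \cite{KW,BLGGT}. These arguments need $\rb$ either
to occur in the cohomology of a Shimura variety, or to lift to characteristic zero at the
lower level. Without self-duality neither is to be expected. The patching argument of
\cite{ACC} handles places of norm $\equiv1\bmod l$, which can be reached by a solvable base
change, but it gives no way to descend a torsion class. The introduction of \cite{CN}
describes the problem as out of reach when $F$ is not totally real. Accordingly, the
asymptotic Fermat theorem is known over many totally real fields \cite{FS,FKS}, whereas over
imaginary fields the results we know of \cite{SS,Tu} assume Serre's modularity conjecture.

The strategy is to replace $\rb$ by $\bar r=\rb_1\oplus\rb_2$, where $\rb_1$ is a twist of
$\rb$ and $\rb_2$ is its conjugate dual, and to work on the Shimura variety of $U(n,n)$. As
in the degree shifting of \cite{ACC}, the twist is chosen so that the boundary contributes
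to the middle degree. There are two new ingredients.
\begin{itemize}
\item The usual Taylor--Wiles primes cannot kill the obstructions to deforming $\bar r$
which lie in $\Hom(\rb_1,\rb_2)$ and $\Hom(\rb_2,\rb_1)$. We show in
proposition \ref{prop-TW} that they can make these obstructions \emph{generic matrices}. The
patched ring is then explicit, and we obtain a cusp form on $U(n,n)$ which is congruent to
$\bar r$ and has the lower level.
\item At a generic point of its reducible locus, the patched ring is the cone over
$\mathbb P^{e-1}\times\mathbb P^{e-1}$, where $e=nd/2$. A chain of maximal Cohen--Macaulay
modules on this cone, each one a twist of the previous one by $\OC(1,0)$, has at most $2e-1$
terms. In the absence of boundary cohomology, the Galois action on the cohomology of the
Shimura variety would produce a chain with $2e+1$ terms.
\end{itemize}
The second point gives the \textbf{main observation} (cf.\ theorem \ref{thm-boundary}):
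\textit{if $\bar r$ occurs in the cohomology of the Shimura variety, then it occurs in the
cohomology of its boundary, at the same level.} This brings us back from $U(n,n)$ to $GL_n$.

We also use Taylor's Ihara avoidance \cite{Ta}, the torsion vanishing of Caraiani--Scholze
\cite{CS}, and an argument of \cite{BLR,Ne}. Residually reducible lifting theorems go back
to \cite{SW}, and in higher rank to \cite{Th,ANT}, where each residual constituent is
conjugate self-dual. Our graded rings are a form of the matrix algebras of \cite{BC}. The
idea of constraining a patched module by the singularities of the patched ring appears in
\cite{Ma}. The last step of theorem B adapts an argument of \cite{FKS}.

\rem Theorem A excludes $F^+=\Q$, so we do not lower the level over an imaginary quadratic
field itself. For theorem B it is enough to do so over one fixed extension. We give no
effective bound for $l$. Three of our inputs, \cite{AHTW,CN,DHKZ}, are cited as preprints.

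\section{The $U(n,n)$-Shimura variety and its boundary}\label{s-shimura}

We write $\epsilon$ for the cyclotomic character, which has Hodge--Tate weight $-1$, and
$\omega$ for its reduction. The ring $\OC$, with uniformizer $\varpi$ and residue field $k$,
is the ring of integers of a large enough finite extension of $\Q_l$. By (H1) we can divide
the places of $F^+$ above $l$ into two sets $J_+$ and $J_-$, each of total degree $d/2$.
We put
$$e=nd/2\ \ge2,\qquad D=n^2d.$$

Fix a finite set $\RC\not\ni l$ of primes such that $S_0$, and the ramified places of $\pi$
away from $l$, lie above $\RC$. For $p\in\RC$ fix a finite Galois extension $L_p/\Q_p$
containing the completions of $F$, over which $\rb$ becomes trivial, $\pi$ acquires
Iwahori-fixed vectors, and whose residue field has order $\equiv1\bmod l$.

\begin{lemma}\label{lem-twist}
There are a character $\bar\chi=\bar\chi'\chi_0:G_F\to\overline\F_l^\times$ and a set $S_1$,
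made of the places of $F^+$ above finitely many primes outside $\RC\cup\{l\}$ which split
completely in $F$, such that:
\begin{itemize}
\item $\bar\chi$ is unramified outside $S_1$ and $l$, and on inertia it equals $1$ above
$J_+$ and $\omega^{-n}$ above $J_-$;
\item $\bar\chi\bar\chi^c$ has order $>n$ on inertia at every place above $S_1$;
\item $\chi_0$ is a Dirichlet character of prime order $N>2n$, with $\chi_0(p)\ne1$ for
$p\in\RC\cup\{l\}$. Here $N$ divides none of $l$, $l-1$, $d$, the $[L_p:\Q_p]$, and the orders
of the images of $\rb$ and $\bar\chi'$.
\end{itemize}
\end{lemma}

\begin{proof}
The first condition prescribes a character of $(\OC_F/l)^\times$, which is trivial on
$(l-1)$-th powers. The degree one primes of $F$ whose norm $p$ is such that the
prime-to-$l$ part of $p-1$ exceeds a given bound have density one. By Grunwald--Wang there are
finitely many of them such that a unit congruent to $1$ modulo these primes is an
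$(l-1)$-th power. Our character therefore extends to an idele class character ramified only
there and at $l$. Multiplying by suitable Dirichlet characters modulo these $p$ gives the
second condition, and defines $\bar\chi'$. Now take $N$ large. By Cebotarev there is a
completely split prime $p_0\equiv1\bmod N$ modulo which no element of $\RC\cup\{l\}$ is an
$N$-th power. Take $\chi_0$ of conductor $p_0$ and order $N$.
\end{proof}

\begin{nota}
We put $\rb_1=\rb\otimes\bar\chi$, $\rb_2=\rb_1^{c,\vee}\otimes\omega^{1-2n}$ and
$\bar r=\rb_1\oplus\rb_2$. We decompose $\ad\bar r=\g_{-1}\oplus\g_0\oplus\g_1$, with
$\g_1=\Hom(\rb_2,\rb_1)$ and $\g_{-1}=\Hom(\rb_1,\rb_2)$.
\end{nota}

Above $J_+$ the weights of $\rb_1$ are $0,\dots,n-1$ and those of $\rb_2$ are
$n,\dots,2n-1$. Above $J_-$ the roles are exchanged.

\begin{lemma}\label{lem-image}
\begin{itemize}
\item[(a)] For $w$ above $l$, $\RC$ or $S_1$, some element of $G_{F_w}\cap\ker\omega$ acts on
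$\rb_1$ and $\rb_2$ by distinct scalars.
\item[(b)] Some $z\in\ker\epsilon$ acts on $\rb_1$ and $\rb_2$ by scalars $\zeta$ and
$\zeta^{-1}$ of order $N$. Some $z'\in G_F$ acts on both by scalars and has
$\omega(z')\neq1$.
\item[(c)] Some $\sigma_0\in G_F\cap\ker\epsilon$ is such that
$\bar r(\gamma\sigma_0\gamma^{-1})$ has distinct eigenvalues for all $\gamma\in G_\Q$.
\item[(d)] Each of $\g_{\pm1}$ is absolutely irreducible, or is the sum of two absolutely
irreducible modules of different dimensions.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) take an element of inertia above $S_1$, and a power of Frobenius prime to $N$ at
the other places. The element $z$ exists by the choice of $N$, and can be taken trivial on all
the conjugates of $\rb$ and $\bar\chi'$. The element $z'$ exists because the joint projective
image of $\rb$ and $\rb^c$ has abelianization of exponent dividing $n<l-1$.

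By Goursat's lemma, the last derived subgroup of the joint projective image of the conjugates
of $\rb$ is a product of copies of $PSL_n(k_0)$, embedded diagonally through automorphisms.
Automorphisms preserve regular semisimplicity, so some commutator product $\sigma_1$ is regular
semisimple in every conjugate. Then $\sigma_0=\sigma_1z$ satisfies (c). Finally, on that
subgroup $\rb\otimes\rb^c$ is an external tensor product, or the standard representation
tensored with a Frobenius twist of itself or of its dual. By Steinberg's theorems it is
irreducible, or $\mathrm{Sym}^2\oplus\wedge^2$, or $\ad^0\oplus1$.
\end{proof}

By (a), at these places the modules $\g_{\pm1}$ have no $H^0$ and no $H^2$, and no $H^1$
if $w\nmid l$. We call a two-dimensional representation of $G_{F_w}$ over $k$, with
$w\mid l$, \emph{special} if its semisimplification is
$\mu\omega^{-i}\oplus\mu\omega^{-i-1}$ with $\mu$ unramified.

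\begin{lemma}\label{lem-l}
Let $w\mid l$ and let $r$ be a semistable lift of $\bar r|_{G_{F_w}}$ with Hodge--Tate weights
$0,\dots,2n-1$ at each embedding.
\begin{itemize}
\item[(a)] It has a subrepresentation $r'$ with weights $0,\dots,n-1$, which lifts $\rb_1$
above $J_+$ and $\rb_2$ above $J_-$. Moreover
$\mathrm{WD}(r)=\mathrm{WD}(r')\oplus\mathrm{WD}(r/r')$.
\item[(b)] If $n=2$, each of the halves $r'$ and $r/r'$ is ordinary when its reduction is
special, and is crystalline when it is not.
\end{itemize}
Conversely, any extension of this shape with crystalline halves is crystalline.
\end{lemma}

\begin{proof}
Let $W$ be semistable with weights in $[0,l-2]$, and suppose that its reduction has an
unramified constituent. We claim that $D_{st}(W)$ has the slope $0$. Otherwise Frobenius is
nilpotent on $\mathfrak M/(\varpi,u)$, where $\mathfrak M$ is the Kisin module of a lattice
\cite{Ki}. But a rank one subquotient of $\mathfrak M/\varpi$, with Frobenius $(u^{a_\tau})$
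and $0\le a_\tau\le l-2$, is unramified only if all the $a_\tau$ vanish.

Apply this to $\wedge^nr\otimes\epsilon^{n(n-1)/2}$, whose weights lie in $[0,n^2]$. We find
that the Newton and Hodge polygons of $r$ meet at $n$, so the $n$ smallest slopes give $r'$.
On inertia $\det r'=\epsilon^{-n(n-1)/2}$. As $n^2<l-1$, this forces the reduction of $r'$ to
consist of the constituents of weights $<n$. A monodromy operator between the halves would go
from slope $n$ to slope $n-1$. It would give a character of each half, the two differing by
$\epsilon$, against lemma \ref{lem-image}(a). This proves (a).

Part (b) follows from the claim and from the fact that a non-crystalline semistable half is
ordinary with special reduction. For the converse, $H^1$ and $H^1_f$ of $\Hom(r/r',r')$ both
have dimension $n^2[F_w:\Q_l]$, since $H^0=H^2=0$.
\end{proof}

Let $\tG/F^+$ be the quasi-split unitary group in $2n$ variables, and $\tX_I$ its locally
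symmetric space of level $I$. It is a Shimura variety of abelian type and dimension $D$, with
reflex field contained in $F$. Let $\partial\tX_I$ be its Borel--Serre boundary. Our levels
will be hyperspecial at inert places, hyperspecial or Iwahori above $l$, and the Siegel
parahoric at $S_1$. At the remaining places they contain the pro-unipotent radical of an
Iwahori subgroup. Let $\sigma$ be the character of the parahoric subgroups at $S_1$ whose
restriction to the Siegel Levi $GL_n(\OC_F\otimes\OC_{F^+_v})$ is the Teichm\"uller lift of
$\bar\chi\circ\det$.

\begin{nota}
The cohomology of $\tX_I$ and of $\partial\tX_I$ will always mean the $\sigma$-eigenspace in
level $\ker\sigma$, localized at the ideal of $\bar r$ in the unramified Hecke algebra of
almost all split places. We say that $\Pi$ is \emph{congruent to $\bar r$} if it is a conjugate
self-dual cuspidal representation of $GL_{2n}(\A_F)$ of weight $0$, unramified at the inert
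places, whose Galois representation $r_\Pi$ has semisimplified reduction $\bar r$.
\end{nota}

\rem We can ignore neatness. It suffices to add full level at a completely split prime which is
a primitive root modulo $l$, and to take invariants under a group of order prime to $l$.

We recall four results. They apply because $d\ge2$.
\begin{itemize}
\item[(R1)] The representation $r_\Pi$ is compatible with the local Langlands correspondence
at all places, and is odd polarized with multiplier $\epsilon^{1-2n}$, cf.\
\cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}.
\item[(R2)] Consider $\tG$, or its definite form which is quasi-split at all finite places. A
discrete representation contributing to our cohomology has a base change $\Pi$ congruent to
$\bar r$, compatible at the split and at the unramified places. Conversely every such $\Pi$
descends \cite{La,Sh}. The base change is cuspidal because $\rb_1$ and $\rb_2$ are exchanged
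by duality and are not cyclotomic twists of each other.
\item[(R3)] We have $H^i(\tX_I,k)=0$ for $i<D$ and $H^i_c(\tX_I,k)=0$ for $i>D$, by
\cite[Theorem 1.1]{CS}. Indeed $\bar r$ has length two, and it is decomposed generic by
lemma \ref{lem-image}(c).
\item[(R4)] The Eichler--Shimura relation holds \cite[\S5.6]{DHKZ}; see also \cite{Lee}. In our
case it reads as follows. There are $d$ elements $\gamma\in G_\Q$ representing a CM type of
$F$, and an integer $\kappa_0$, with the following property. Put
$$V(r)=\epsilon^{\kappa_0}\otimes\bigotimes_\gamma\wedge^nr^\gamma,
\qquad r^\gamma(g)=r(\gamma g\gamma^{-1}).$$
Then at almost all places of degree one, Frobenius acting on the cohomology of $\tX_I$ is
killed by the Hecke polynomial, whose value at $\Pi$ is its characteristic polynomial on
$V(r_\Pi)$.
\end{itemize}

\begin{prop}\label{prop-boundary}
\begin{itemize}
\item[(a)] The groups $H^*(\partial\tX_I,\OC)$ are torsion.
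\item[(b)] Let $I$ be Iwahori at $S_0$ and hyperspecial outside $S_0\cup S_1$. If
$H^*(\partial\tX_I,k)\ne0$, then $\rb$ has level $I_0(S_0)$.
\item[(c)] Suppose that $\pi$ has Iwahori-fixed vectors everywhere, and that its ramified places
are split over $F^+$. Let $I$ be Iwahori at these places and hyperspecial at the other places
outside $S_1$. Then some $\Pi$ congruent to $\bar r$ contributes to $H^D(\tX_I,\OC)[1/l]$.
\end{itemize}
\end{prop}

\begin{proof}
By \cite[Theorem 2.4.2]{ACC} and its proof, only the stratum of the Siegel parabolic $P$
contributes. It is a disjoint union, over $g\in P(\A^\infty)\backslash\tG(\A^\infty)/I$, of
torus bundles over spaces $X_{I_g}$. We can take Weyl elements for the $g$. The Leray spectral
sequence has terms $H^i(X_{I_g},\wedge_g^j\otimes\sigma_g)$, where $\wedge_g^j$ is an exterior
power of the dual of a lattice in the unipotent radical at $l$. The Hecke algebra acts through
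the Satake map, so only the maximal ideals of $\rb_1$ and $\rb_2$ can occur. Each of them
prescribes the character by which the central units at $l$ and $S_1$ act on the coefficients
modulo $\varpi$.

Now $\wedge_g^j$ is a sum of pieces indexed by integers $0\le j_\tau\le n^2$, for
$\tau:F^+\to\overline\Q_l$, with central characters $\prod\tau(xx^c)^{-j_\tau}$. These
characters are distinct modulo $\varpi$. The pieces $j_\tau=0$ and $j_\tau=n^2$ have rank one,
and by Kostant's theorem they correspond to the Hodge--Tate weights $0,\dots,n-1$ and
$n,\dots,2n-1$. At a place of $S_1$ the double cosets are indexed by $0\le i\le n$, with central
characters $\bar\chi^n(\bar\chi\bar\chi^c)^{-i}$, which are also distinct. So for $\rb_1$ we
must have $i=0$ at $S_1$, $j_\tau=0$ above $J_+$ and $j_\tau=n^2$ above $J_-$. For $\rb_2$ we
must have the opposite extremes. In both cases $j=D/2$, so the spectral sequence degenerates.
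Untwisting by finite order characters of the determinant, we obtain for $B=\OC$ or $k$
\begin{equation}\label{eq-boundary}
H^{i+D/2}(\partial\tX_I,B)\simeq\bigoplus_gH^i(X_{I_g},B(\psi_g))_{\m_g}.
\end{equation}
Here $g$ runs over the surviving cosets, $I_g$ is maximal at $S_1$, and $\m_g$ is the ideal of
$\rb$ or of $\rb^{c,\vee}\omega^{1-n}$. The character $\psi_g$ is the pro-$l$ part of
$\prod_w(\mathrm N_{F_w/\Q_l}\circ\det)^{\pm n}$, where $w$ runs over the places above $J_-$ in
the first case and above $J_+$ in the second.

By Dirichlet's unit theorem, $\psi_g(u)\ne1$ for some central global unit $u\in I_g$. As
$\psi_g(u)-1$ kills the cohomology, we get (a). Since $\psi_g\equiv1\bmod\varpi$, and since
$x\mapsto{}^tc(x)^{-1}$ exchanges the two ideals, we get (b).

For (c) take $g=1$. Put $\Psi=(1+T)^{(\log\psi_1)/l}$ and
$C=R\Gamma(X_{I_1},\OC[[T]](\Psi))_{\m_1}$. The unit $u$ shows that the localization of
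$H^i(C)$ at the prime $(T)$ is killed by $T$. Let $h^i$ be its dimension. Then
$H^i(X_{I_1},\OC)_{\m_1}$ has rank $h^i+h^{i+1}$. This cohomology is rationally cuspidal
\cite[Theorem 2.4.10]{ACC}, and $\pi$ contributes to it. Its Poincar\'e polynomial is thus a
nonzero multiple of $x^{q_0}(1+x)^{2e-1}$, where $q_0=dn(n-1)/2$. Hence $\sum h^ix^i$ is a
nonzero multiple of $x^{q_0+1}(1+x)^{2e-2}$. As $D/2=q_0+e$, we get $H^{D/2}(C)\neq0$.

Specialize $\Psi$ to $\psi_1$. Nakayama's lemma and \eqref{eq-boundary} give
$H^D(\partial\tX_I,\OC)\ne0$. By (R3), $H^D(\tX_I,\OC)$ is torsion free and surjects onto this
group. By (a) its rational classes are interior, so they come from the discrete spectrum, and we
conclude by (R2).
\end{proof}

\section{A graded deformation ring}\label{s-deformation}

Let $\Omega=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$ and
$\GC=(GL_{2n}\times GL_1)\rtimes\{1,\jmath\}$, where
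$\jmath(g,\mu)\jmath^{-1}=(\mu\,\Omega\,{}^tg^{-1}\Omega,\mu)$. The multiplier sends $(g,\mu)$ to
$\mu$ and $\jmath$ to $-1$. This is the group $\GC_{2n}$ of \cite{CHT}. Conjugation by
$\diag(t1_n,1_n)$ extends to an action of $\mathbb G_m$ fixing $\jmath$. Let $\mathcal M$ be its
fixed subgroup, and $\PC_+$ and $\PC_-$ the block upper and lower triangular subgroups.

Sending a complex conjugation to $\jmath$ extends $\bar r$ to a homomorphism
$G_{F^+}\to\mathcal M(k)$ with multiplier $\omega^{1-2n}$. The module $\g_0$ is then induced from
$\ad\rb$. The invariants of a complex conjugation in $\g_{\pm1}$ have dimension $n(n-1)/2$.

In this section and the next, $S$ is a finite set of places of $F^+$ outside which $\rb$ is
unramified. It consists of the places above $l$, the set $S_1$, and some split places above
$\RC$. A \emph{Taylor--Wiles place} is a place $v\notin S$, above a completely split prime
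$\equiv1\bmod l$, at which the Frobenius eigenvalues of $\bar r$ are distinct. The modules
$\g_{\pm1}$ have no cohomology at such a place. Put
$$V_\pm=\ker\Bigl(H^1(G_{F^+,S},\g_{\pm1})\to\bigoplus_{v\in J_\mp}H^1(G_v,\g_{\pm1})\Bigr),
\qquad n_\pm=\dim V_\pm.$$
By the Greenberg--Wiles formula, $n_\pm$ exceeds the dimension of the dual Selmer group by
$n^2d/2-n(n-1)d/2=e$.

Let $Q$ be a finite set of Taylor--Wiles places. Consider the $\GC$-valued lifts of $\bar r$,
unramified outside $S\cup Q$ and with multiplier $\epsilon^{1-2n}$, whose restriction at each
$v\in J_\pm$ is strictly equivalent to a homomorphism into $\PC_\pm$. The last condition is closed,
because $H^0(G_v,\g_{\mp1})=0$. The group $\mathbb G_m$ acts on the universal lifting ring. Killing
homogeneous coordinates dual to the coboundaries, we obtain an equivariant hull $R_Q$ with a
versal lift $r_Q$. We write $R_{Q,j}$ for the part of degree $j$. The upper right, diagonal and
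lower left blocks of $r_Q$ have degrees $1$, $0$ and $-1$.

\begin{lemma}\label{lem-presentation}
The ring $R_Q$ is a quotient of $\OC[[x,b_1,\dots,b_{n_+},c_1,\dots,c_{n_-}]]$. The variables
$x$ have degree $0$ and are dual to $H^1(G_{F^+,S\cup Q},\g_0)$. The $b_i$ have degree $1$ and
are dual to $V_+$, and the $c_i$ have degree $-1$ and are dual to $V_-$. The kernel is generated
by elements of degree $0$ and by at most $n_\pm-e$ elements of degree $\pm1$.
\end{lemma}

\begin{proof}
The usual obstruction map is $\mathbb G_m$-equivariant. So before imposing conditions at $l$, the
hull has $h^1(\g_j)$ generators and at most $h^2(\g_j)$ relations in degree $j$. The condition at
$v\in J_\mp$ says that the $h^1(G_v,\g_{\pm1})$ variables of degree $\pm1$ of the local hull map
to zero. By the Euler characteristic formulas, the number of generators minus the number of
relations in degree $\pm1$ is then at least $dn(n+1)/2-dn^2/2=e$. Eliminating superfluous
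variables preserves this difference.
\end{proof}

\begin{lemma}\label{lem-traces}
The $R_{Q,0}$-algebra generated by the $r_Q(g)^{(2n)!}$, for $g\in G_F$, is
$$\EC_Q=\begin{pmatrix}M_n(R_{Q,0})&M_n(R_{Q,1})\\M_n(R_{Q,-1})&M_n(R_{Q,0})\end{pmatrix}.$$
The $\OC$-algebra $R_{Q,0}$ is topologically generated by the $\tr r_Q(g)$, for $g\in G_F$.
\end{lemma}

\begin{proof}
Modulo the maximal ideal of $R_{Q,0}$, the four blocks become $M_n(k)$, $M_n(V_+^*)$,
$M_n(V_-^*)$ and $M_n(k)$. In the finite image of $G_F$, the $(2n)!$-th powers generate a normal
subgroup of index prime to $lN$. On this subgroup $\rb_1$ and $\rb_2$ remain irreducible and
distinct, and the nonzero classes of $V_\pm$ remain nonsplit extensions. So it spans the reduced
algebra, and Nakayama's lemma gives the first assertion.

The closure of the image of $\OC[G_F]$ contains an idempotent $\iota$ lifting $\diag(1_n,0)$,
and it is conjugate in $\EC_Q$ to $\diag(1_n,0)$. Modulo the ideal $R_{Q,1}R_{Q,-1}$ our ring is
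a quotient of the deformation ring of $\rb_1$, so the $\tr(\iota\,r_Q(g))$ generate it. The
$\tr(\iota\,r_Q(g)(1-\iota)r_Q(h))$ generate the ideal $R_{Q,1}R_{Q,-1}$. The traces therefore
span the cotangent space.
\end{proof}

\begin{nota}
For $w$ a place of $F$ above $S$, let $R_w$ be the hull of $\rb_1|_{G_{F_w}}$. Put
$R_{loc}=\widehat\bigotimes_wR_w$ and $h_w=\dim H^0(G_{F_w},\ad\rb)$.
\end{nota}

By lemma \ref{lem-image}(a), the restriction of $r_Q$ to $G_{F_w}$ is an extension of two
graded halves, one of which lifts $\rb_1$. That half is defined over $R_{Q,0}$. We choose a map
$R_{loc}\to R_{Q,0}$ inducing these halves. A conjugation-invariant condition on lifts cuts out
a quotient of $R_w$, and the corresponding lifting ring is a power series ring over this quotient
in $n^2-h_w$ variables.

\rem Let $\Pi$ be congruent to $\bar r$. By (R1) and \cite[Lemma 2.1.5]{CHT}, $r_\Pi$ extends to
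a homomorphism into $\GC(\overline\Z_l)$. A residual subrepresentation $\rb_i$ is isotropic, so
we may assume that the reduction lies in $\PC_+$ or $\PC_-$, with Levi part $\bar r$. Conjugating
by $\diag(t1_n,t^{-1}1_n)$, with $t$ of small nonzero valuation, makes the reduction equal to
$\bar r$. Hence $r_\Pi$ gives a point of $R_Q$, provided that it is unramified outside $S\cup Q$
and has at $l$ a subrepresentation as in lemma \ref{lem-l}(a).

\section{Taylor--Wiles primes and generic obstructions}\label{s-TW}

Adding zero relations if necessary, write the relations of degree $\pm1$ of $R_Q$ as
$$\sum_ja_{ij}b_j=0\quad(1\le i\le n_+-e),\qquad\sum_ja'_{ij}c_j=0\quad(1\le i\le n_--e),$$
with $a_{ij}$ and $a'_{ij}$ in the maximal ideal in degree $0$. The relative tangent space of
$R_Q/(b,c)$ over $R_{loc}$ is
$$\tf=\ker\Bigl(H^1(G_{F^+,S\cup Q},\g_0)\to\bigoplus_{v\in S}H^1(G_v,\g_0)\Bigr).$$

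\begin{prop}\label{prop-TW}
Let $t$ be large enough. For every $m\ge1$ there is a set $Q$ of $t$ Taylor--Wiles places, above
distinct primes $\equiv1\bmod l^m$, such that
$$\dim\tf=1+2nt-dn^2-\sum_wh_w$$
and such that the $a_{ij}$ and $a'_{ij}$ are linearly independent as linear forms on $\tf$.
\end{prop}

\begin{proof}
Put $\uf_\pm=\Hom(V_\pm,\g_{\pm1})$ and $\uf=\uf_+\oplus\uf_-$. Let $\beta$ be a cocycle with
values in $\uf$ representing the tautological class. Let $\af$ be the adjoint module of the
homomorphism $(\beta,\bar r):G_{F^+,S}\to\uf\rtimes\mathcal M(k)$. It is an extension
$$0\to\uf\to\af\to\g_0\to0,\qquad g(X,u)=(gX,\ gu+[\beta(g),gX]).$$

\smallskip\noindent\textit{First step: every nonzero $y\in H^1(G_{F^+,S},\af^*(1))$ is nonzero at
infinitely many Taylor--Wiles places above primes $\equiv1\bmod l^m$.}

Let $L$ be the field cut out by $\bar r$ and $\omega$. The elements $z$ and $z'$ show that the
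irreducible summands of $\uf$ have no constituent in common with $\uf^*(1)$, and that $\g_1$ and
$\g_{-1}$ have none in common. They also show that
$H^1(\mathrm{Gal}(L(\mu_{l^m})/F^+),-)$ vanishes on $\uf$, on $\uf^*(1)$ and on $\g_0^*(1)$.

The $\sigma_0$-coinvariants of $\af^*(1)$ are those of $\g_0^*(1)$. Every nonzero submodule of
$\g_0^*(1)$ has nonzero image in them, because its projection to one of the factors $\ad\rb_i$
contains the scalars or $\ad^0$. It is therefore enough to find a normal subgroup $H$ of
$G_{F^+}$, contained in $G_{L(\mu_{l^m})}$, on which $y$ is an equivariant homomorphism with
values in $\g_0^*(1)$, not identically zero. Indeed, for some $h\in H$ the value $y(h\sigma_0)$
is then nonzero in the coinvariants, and Cebotarev's theorem applies.

Let $\bar y$ be the image of $y$ in $H^1(\uf^*(1))$. If $\bar y=0$, then $y$ comes from
$\g_0^*(1)$, and we take $H=G_{L(\mu_{l^m})}$. Suppose that $\bar y\ne0$, and take for $H$ the
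commutator subgroup of $G_L$. It acts trivially on $\af$, and for $g,h\in G_L$ we have, up to a
fixed sign,
$$y([g,h])=\langle\beta(g),\bar y(h)\rangle-\langle\beta(h),\bar y(g)\rangle\in\g_0^*(1),$$
where $\langle u,u^*\rangle$ is the linear form $X\mapsto u^*([u,X])$. Let $\uf'$ and $\uf''$ be
the spans of $\beta(G_L)$ and $\bar y(G_L)$. As they have no common constituent, the span of
$(\beta,\bar y)(G_L)$ is $\uf'\oplus\uf''$. By bilinearity, $y(H)$ spans
$\langle\uf',\uf''\rangle$. Since $\uf''\ne0$, it remains to check that $[\uf',\g_0]=\uf$.

Let $W$ be an irreducible summand of $\g_{\pm1}$, and let $V_W$ be the corresponding summand of
$V_\pm$. By inflation--restriction, $\uf'=\bigoplus_W\Hom(V_W,W)$. The submodule $[W,\g_0]$
contains $W$, and $\g_{\pm1}$ is irreducible under the Lie algebra $\g_0$. By
lemma \ref{lem-image}(d) we get $[W,\g_0]=\g_{\pm1}$, as required.

\smallskip\noindent\textit{Second step: counting dimensions.}
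For $t\ge\dim H^1(G_{F^+,S},\af^*(1))$, we can now choose $Q$ such that no nonzero class of this
group is trivial at all places of $Q$. The same then holds for its subgroup
$H^1(G_{F^+,S},\g_0^*(1))$. The Greenberg--Wiles formula gives the value of $\dim\tf$.

Put $\uf_v=\uf_\pm$ for $v\in J_\pm$, and $\uf_v=\uf$ at the other $v\in S$. Let $\Sel(\af)$ be
the group of classes in $H^1(G_{F^+,S\cup Q},\af)$ which vanish in $H^1(G_v,\af/\uf_v)$ for all
$v\in S$. Its dual Selmer group is zero. Its local terms in the Greenberg--Wiles formula are the
sums of those of $\tf$ and of $\Hom(V_+,V_+)\oplus\Hom(V_-,V_-)$, the Selmer group of $\uf$.
Therefore
$$\dim\Sel(\af)-h^0(\af)=(\dim\tf-1)+(n_++n_-)e.$$
The kernel of $\Sel(\af)\to\tf$ contains the image of the Selmer group of $\uf$, which has
dimension $n_+^2+n_-^2-1+h^0(\af)$. So the image of $\Sel(\af)$ in $\tf$ has codimension at least
$n_+(n_+-e)+n_-(n_--e)$. This is the number of the $a_{ij}$ and $a'_{ij}$.

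It thus suffices to show that any $\delta\in\tf$ killed by all these forms lies in that image.
Such a $\delta$ defines a graded map
$$R_Q\to k[\varepsilon]/(\varepsilon^2)\otimes_k(k\oplus V_+^*\oplus V_-^*),$$
where $V_+^*\oplus V_-^*$ has square zero. The resulting lift is a first order deformation of
$(\beta,\bar r)$, that is, a class in $H^1(\af)$ lifting $\delta$. For $v\in J_\pm$, modulo
$\uf_v$ the lift is valued in $\PC_\mp$ and is equivalent to one valued in $\PC_\pm$. It is thus
equivalent to its Levi part, which is trivial since $\delta_v=0$. At the other places of $S$ the
module $\uf$ is acyclic. So the class lies in $\Sel(\af)$.
\end{proof}

\begin{nota}
Fix such a $t\ge2e$, and choose a set $Q_m$ for each $m$. Let $A=\bigoplus A_j$ be the graded ring
obtained from
$$R_{loc}[[\,\xi,a,a'\,]][b,c]/(ab,\ a'c)$$
by completing its part of degree zero at the maximal ideal. Here $a$ and $a'$ are matrices of
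indeterminates of size $(n_\pm-e)\times n_\pm$, and the variables $\xi$, $a$, $a'$ are $\dim\tf$ in
number. For a quotient $C$ of $R_{loc}$ we put $A^C=A\otimes_{R_{loc}}C$.
\end{nota}

Proposition \ref{prop-TW} provides graded surjections of $R_{loc}$-algebras
$A\to\bigoplus_jR_{Q_m,j}$.

\begin{lemma}\label{lem-components}
Let $C$ be $\OC$-flat and equidimensional of dimension $1+\sum h_w+dn(n-1)$, and suppose that the
components of $C[1/l]$ and of $C/\varpi$ are geometrically irreducible. Then $A_0^C$ is
equidimensional of dimension $1+2nt$. The minimal primes of $A_0^C$ and of $A_0^C/\varpi$
correspond bijectively to those of $C$ and of $C/\varpi$, compatibly with inclusions. The ring
$A_0^C/(b_ic_j)=C[[\xi,a,a']]$ has dimension $1+2nt-(2e-1)$.
\end{lemma}

\begin{proof}
Over any field, the variety $\{ab=0\}$ is smooth where $b\ne0$, and the locus $b=0$ has
codimension $e\ge2$ in it. It is therefore a normal complete intersection, and so is its product
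with $\{a'c=0\}$. The ring of invariants of $\mathbb G_m$ is normal, and so is its completion.
Thus $A_0^C=C\widehat\otimes A^\circ$, where $A^\circ$ is $\OC$-flat with geometrically integral
special fibre. Its relative dimension is $\dim\tf+2e-1$. Now apply \cite[Lemma 3.3]{BLGHT}.
\end{proof}

We shall patch the following kind of data. Let $\Delta_Q$ be the $l$-part of
$\prod_{v\in Q}(k(v)^\times)^{2n}$. Start from a torsion free localized space $H$ of automorphic
forms of level $I$. Define $H_Q$ by taking Iwahori level at $Q$, passing to the subgroup with
quotient $\Delta_Q$, and localizing the $U$-operators at $Q$ at an ordering of the residual
Frobenius eigenvalues. In our applications:
\begin{itemize}
\item $H_Q$ is free over $\OC[\Delta_Q]$, with coinvariants $H$;
\item $H_Q[1/l]$ is a semisimple Hecke module, and its eigenvalues come from representations
$\Pi$ which give points of $R_Q$.
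\end{itemize}
By lemma \ref{lem-traces}, $R_{Q,0}$ then acts on $H_Q$ through the Hecke algebra. By (R1),
$\Delta_Q$ acts through the eigenvalues of inertia at $Q$, which lie in $R_{Q,0}$.

Fix a non-principal ultrafilter on the indices $m$ and patch as in \cite[\S9]{Sc2}: a sequence of
$A_0$-modules $Y_m$ gives the inverse limit over $i$ of the ultraproducts of the
$Y_m/\m_{A_0}^iY_m$. We obtain
\begin{itemize}
\item a graded quotient $R_\infty$ of $A$, a surjection $R_{\infty,0}\to R_{\emptyset,0}$, and a
graded representation $r_\infty$ over $R_\infty$ of the abstract group $\Gamma=\prod_mG_F$;
\item a map from $S_\infty=\OC[[\Z_l^{2nt}]]$ to $R_{\infty,0}$, such that the augmentation ideal
maps to zero in $R_{\emptyset,0}$;
\item an $R_{\infty,0}$-module $M_\infty$, finite free over $S_\infty$, with coinvariants $H$.
\end{itemize}
An ideal of $R_{loc}$ which vanishes at all the $r_\Pi$ that occur kills $M_\infty$. If it defines
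a ring $C$ as in lemma \ref{lem-components}, then $M_\infty$ is maximal Cohen--Macaulay over
$A_0^C$, and its support is a union of irreducible components.

\section{Automorphic congruences}\label{s-congruences}

The aim of this section is the following statement.

\begin{thm}\label{thm-congruence}
Let $I$ be Iwahori at $S_0$ and hyperspecial outside $S_0\cup S_1$. Then $H^*(\tX_I,k)\neq0$.
\end{thm}

Choose an imaginary quadratic field in which $l$ and the primes of $\RC$ and under $S_1$ split.
Choose also a solvable totally real Galois extension of $\Q$, with completions $L_p$ at $p\in\RC$,
and split at $l$ and at the primes under $S_1$, cf.\ \cite[Lemma 4.1.2]{CHT}. Let $F'$ be their
compositum with $F$. We can arrange that $F'$ is linearly disjoint over $F$ from the field cut out
by $\omega$ and the conjugates of $\rb$ and $\bar\chi$. Then lemma \ref{lem-image} remains true
over $F'$, and \S\S\ref{s-shimura}--\ref{s-TW} apply to $F'$, with $S$ the set of all places above
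$l$, $\RC$ and $S_1$. These places are all split in $F'/F'^+$. \textit{Until the end of
proposition \ref{prop-lifting} we work over $F'$.}

We define quotients $C^{\mathbf1}$ and $C^\zeta$ of $R_{loc}$, place by place.
\begin{itemize}
\item Above $S_1$ we take the unramified lifts twisted by the Teichm\"uller lift of $\bar\chi$.
At a non-special $w\mid l$ we take the Fontaine--Laffaille lifts. These rings are formally smooth.
\item Above $\RC$, where $\rb_1$ is unramified and scalar, we take the lifts on which a generator
of tame inertia has characteristic polynomial $(X-1)^n$, respectively $\prod(X-\zeta_i)$ for
distinct $l$-th roots of unity $\zeta_i$. By \cite[Proposition 3.1]{Ta} the two rings agree modulo
$\varpi$, the second is irreducible, and in the first every generic point of the special fibre lies
on a unique component. All components have characteristic zero and the expected dimension.
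\item At a special $w\mid l$, so that $n=2$, we take the lifts which, up to the appropriate power of
$\epsilon$, are extensions of $\mu_2\theta^{-1}\epsilon^{-1}$ by $\mu_1\theta$ with $\mu_1,\mu_2$
unramified. For $C^{\mathbf1}$ we put $\theta=1$. For $C^\zeta$ we take for $\theta$ a character of
order $l$ and conductor $l^2$, trivial on $l\in F_w^\times$.
\end{itemize}

The last rings have the same properties as those of \cite{Ta}. Indeed, put $f=[F_w:\Q_l]$ and
$\delta=\mu_1\mu_2^{-1}\theta^2$. The maximal pro-$l$ quotient of $G_{F_w}$ is free, on a Frobenius
lift $g_0$ and elements $g_1,\dots,g_f$ of inertia, which we choose so that $\theta(g_i)=1$ for
$i\ne1$. By local duality the extension classes in $H^1(\delta\epsilon)$ are the vectors
$(y_0,\dots,y_f)$ such that $\sum(\delta^{-1}(g_i)-1)y_i=0$. By (H4) the residual class is peu
ramifi\'ee, that is $\bar y_0=0$. So the lifting ring has dimension $1+4+f$, and is defined in a
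formally smooth ring by the single equation
$$yy_0+(\theta^{-2}(g_1)-1)\,y_1=0,\qquad y=\delta^{-1}(g_0)-1.$$
For $\theta=1$ this has two smooth components. For $\theta\ne1$ it is geometrically irreducible. The
two equations agree modulo $\varpi$.

\begin{prop}\label{prop-lifting}
There is a torsion free localized space $H^{\mathbf1}$ of forms on the definite unitary group whose
support contains every prime of $R_{\emptyset,0}$ lying above $\Spec C^{\mathbf1}$.
\end{prop}

\begin{proof}
We take the parahoric level with character $\sigma$ at $S_1$, and Iwahori level above $\RC$. For
$v\mid l$ choose $w\mid v$. Let $P_v\subset GL_{2n}$ be the standard parabolic obtained from the
partition $(n,n)$ by cutting each special half into $(1,1)$. Take for level the matrices which lie
in $P_v$ modulo $l^2$. Take the ordinary part for the Hecke operator of a strictly dominant central
element of its Levi. At the other places the level is hyperspecial. This defines $H^{\mathbf1}$.

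We define $H^\zeta$ in the same way with a character. Above $\RC$ it is given by $2n$ distinct
characters of order dividing $l$ on the diagonal entries. On each special half it is
$\theta(g_{11}/g_{22})$. Then $H^{\mathbf1}/\varpi=H^\zeta/\varpi$, and likewise at each level $Q$.

We claim that $\Pi_w$ has such an ordinary vector if and only if $r_\Pi$ has at $w$ a filtration as in
lemma \ref{lem-l}(a) whose halves satisfy the conditions listed above. The argument is the usual one,
cf.\ \cite{Ge} and \cite[\S3.1]{CN}. By Casselman's theorem, the vectors of finite slope are computed
in the Jacquet module for $P_v$. By (R1), an ordinary vector makes the Newton and Hodge polygons meet
at the end of every block, which gives the filtration. Once the filtration exists, the proof of
lemma \ref{lem-l}(a) identifies the reductions of the halves, and shows that $\Pi_w$ is induced from
the two representations of $GL_n$ corresponding to them. The claim then says that a half is spherical
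if and only if it is crystalline, or it is the usual statement about ordinary vectors for $GL_2$.

Apply proposition \ref{prop-boundary}(c) to the base change of $\pi$. We get a $\Pi$ congruent to
$\bar r$ which has the required invariants away from $l$. At $l$ it is semistable, and crystalline if
$n>2$. By lemma \ref{lem-l}, the claim and (R2), we have $H^{\mathbf1}\ne0$.

We now patch the two spaces simultaneously, as in \cite{Ta}. We obtain nonzero $A_0$-modules with
$M_\infty^{\mathbf1}/\varpi\simeq M_\infty^\zeta/\varpi$. The support of $M_\infty^\zeta$ is
contained in a finite union of sets $\Spec A_0^{C^\zeta}$, indexed by the ways of distributing the $2n$
roots of unity between the two halves at each place above $\RC$. By lemma \ref{lem-components} each of
these sets is irreducible of dimension $\dim S_\infty$. So the support contains one of them.

Hence the support of $M_\infty^{\mathbf1}$ contains the whole special fibre of
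$\Spec A_0^{C^{\mathbf1}}$. It is a union of components, and each generic point of the special fibre
lies on only one component. It is therefore all of $\Spec A_0^{C^{\mathbf1}}$. We conclude by
reducing modulo the augmentation ideal of $S_\infty$.
\end{proof}

\textit{We return to $F$}, with $S$ consisting of $S_0$, $S_1$ and the places above $l$. Let
$R^{min}$ be the graded quotient of $R_\emptyset$ on which the halves lifting $\rb_1$ are
Fontaine--Laffaille at $l$, minimally ramified at $S_0$ in the sense of \cite[\S2.4.4]{CHT}, and
twisted unramified at $S_1$.

\begin{lemma}\label{lem-dimension}
We have $\dim R_0^{min}\ge1$.
\end{lemma}

\begin{proof}
The local conditions are liftable, since those on the halves are and since $H^2(G_v,\g_{\pm1})=0$.
The obstruction argument of \cite[Lemma 2.2.11]{CHT} is equivariant. It presents $R^{min}$ as a
quotient of $P=\OC[[x_1,\dots,x_{n_0},b,c]]$, the number of relations in degree $j$ being at most the
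dimension of the dual Selmer group of $\g_j$. By the Greenberg--Wiles formula this dimension is
$n_\pm-e$ in degree $\pm1$. In degree $0$ it is
$$n_0-\bigl(1+dn(n-1)-dn^2\bigr)=n_0+2e-1.$$
So there are at most $n_0+n_++n_--1=\dim P_0-1$ relations.

The part of degree zero of their Koszul complex is a complex of sums of modules $P_j$ with
$-(n_+-e)\le j\le n_--e$. These modules are maximal Cohen--Macaulay over $P_0$, cf.\ \cite{St}.
Indeed, the local cohomology of the polynomial ring along $(b)$ lives in degrees $\le-n_+$, and along
$(c)$ in degrees $\ge n_-$. By Mayer--Vietoris, for $-n_+<j<n_-$ its local cohomology of degree $j$
along $(b_ic_{i'})$ is concentrated in cohomological degree $n_++n_--1$.

If $R_0^{min}$ were Artinian, we would have a complex of length $<\dim P_0$ of maximal
Cohen--Macaulay modules, with homology of finite length and $H_0\ne0$. The acyclicity lemma of
Peskine--Szpiro excludes this.
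\end{proof}

\begin{proof}[Proof of theorem \ref{thm-congruence}]
The restriction to $F'$ of the versal lift over $R^{min}$ satisfies the conditions defining
$C^{\mathbf1}$. This can be checked on the $\overline\Z_l$-points of the smooth local rings, where it
is clear. Let $\mathfrak p$ be a prime of $R_0^{min}$ of dimension one. By
proposition \ref{prop-lifting}, the traces of $G_{F'}$ in $R_0^{min}/\mathfrak p$ lie in a quotient of
a Hecke algebra, so they are integral over $\OC$. Considering eigenvalues of powers, we see that the
traces of $G_F$ are also integral. If $l\in\mathfrak p$, they would all lie in $k$, and
lemma \ref{lem-traces} would give $R_0^{min}/\mathfrak p=k$. So $R^{min}[1/l]\ne0$.

Let $r$ be a $\overline\Z_l$-point of $R^{min}$. By proposition \ref{prop-lifting} and (R2), its
restriction to $G_{F'}$ is automorphic up to semisimplification. This restriction is irreducible.
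Otherwise it has a constituent lifting $\rb_1$, whose determinant has Hodge--Tate weight $n(n-1)/2$
above $J_+$ and $n(n-1)/2+n^2$ above $J_-$. But for an algebraic character of a CM field, the sum of
the weights at $\tau$ and $\tau c$ does not depend on $\tau$.

By solvable descent \cite[Lemma 1.4]{BLGHT}, we have $r=r_\Pi$ for some $\Pi$ over $F$. By
lemma \ref{lem-l}, $r$ is crystalline at $l$. By (R1), $\Pi$ is unramified outside $S_0\cup S_1$, has
Iwahori-fixed vectors at $S_0$, and has a $\sigma$-eigenvector at $S_1$. We conclude by (R2).
\end{proof}

\section{Level lowering}\label{s-lowering}

Let $\kappa$ be a field. Let $\Lambda=\bigoplus\Lambda_j$ be obtained from
$\kappa[b_1,\dots,b_e,c_1,\dots,c_e]$, with $\deg b_i=1$ and $\deg c_i=-1$, by completing the part
of degree zero at its vertex. Then $\Lambda_0$ is a normal domain of dimension $2e-1\geq 3$.

\begin{lemma}\label{lem-koszul}
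Let $M_0,\dots,M_{2e-1}$ be finite $\Lambda_0$-modules of depth at least $2e-1$. Suppose given
commuting maps $b_i:M_j\to M_{j+1}$ and $c_i:M_{j+1}\to M_j$, whose composites are the
multiplications by the elements $b_ic_{i'}\in\Lambda_0$. Then $M_e=0$.
\end{lemma}

\begin{proof}
Consider the Koszul complex of the $b_i$,
$$0\to M_0\to M_1^{\oplus e}\to\cdots\to M_{e-1}^{\oplus e}\to M_e\to0.$$
It is exact on the punctured spectrum, where locally one of the $b_i$ is an isomorphism. Its length
$e$ is less than $2e-1$, so by the acyclicity lemma it is exact. Hence $M_e=\sum b_iM_{e-1}$. In the
same way, the Koszul complex of the $c_i$ going from $M_{2e-1}$ to $M_{e-1}$ gives
$M_{e-1}=\sum c_iM_e$. Nakayama's lemma gives $M_e=0$.
\end{proof}

The next lemma is a version of the results of \cite{BLR,Ne}.

\begin{lemma}\label{lem-isotypic}
Let $V$ and $W$ be finite dimensional representations of a group $\Gamma$ over an algebraically
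closed field of characteristic zero. Suppose that the Zariski closure of $\Gamma$ in $GL(V)$ is
connected reductive, and that $V$ is an irreducible minuscule representation of it. If every
$g\in\Gamma$ is killed on $W$ by its characteristic polynomial on $V$, then $W\simeq V^{\oplus m}$.
\end{lemma}

\begin{proof}
The relation persists on the closure of $\Gamma$ in $GL(V)\times GL(W)$. The kernel $U$ of the
projection to $GL(V)$ is therefore unipotent. Choose a Levi factor, with maximal torus $T$. The
weights of $T$ on $W$ are weights of $V$, so $W\simeq V^{\oplus m}$ under the Levi factor. Its centre
then acts trivially on $\mathrm{Lie}\,U\subset\mathrm{End}(W)$. If $U\ne1$, it follows that $T$
centralizes some $u\neq1$ in $U$. Take $x\in T$ with distinct eigenvalues on $V$. Then $xu$ is killed
by a separable polynomial although it is not semisimple, which is absurd.
\end{proof}

\begin{thm}\label{thm-boundary}
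Let $I$ be Iwahori at $S_0$ and hyperspecial outside $S_0\cup S_1$. If $H^*(\tX_I,k)\ne0$, then
$H^*(\partial\tX_I,k)\ne0$.
\end{thm}

\rem The proof uses the hypotheses on $F$, $l$ and $\rb$, but not the existence of $\pi$.

\begin{proof}
Suppose that $H^*(\partial\tX_I,k)=0$. By (R3), the cohomology of $\tX_I$ modulo $\varpi$ is then
concentrated in degree $D$, and $H=H^D(\tX_I,\OC)$ is free and nonzero.

\smallskip\noindent\textit{First step: patching.}
At a Taylor--Wiles place the Iwahori--Hecke algebra over $k$ is $k[\Z^{2n}\rtimes\mathfrak S_{2n}]$.
Localizing at distinct eigenvalues identifies cohomology in Iwahori level with cohomology in
hyperspecial level, as in \cite[Lemma 6.5.9]{ACC}. It follows that the localized cohomology in level
$Q$ is concentrated in degree $D$, and that this group $H_Q$ is free over $\OC[\Delta_Q]$ with
coinvariants $H$. By proposition \ref{prop-boundary}(a), (R2) and lemma \ref{lem-l}, the construction
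of \S\ref{s-TW} applies.

We take for $C$ the completed tensor product of the Fontaine--Laffaille rings at $l$, of the twisted
unramified rings at $S_1$, and of the maximal reduced $\OC$-flat quotients of the $R_w$ at $S_0$. The
latter have the expected dimension \cite[\S1.3]{BLGGT}. The group $\Gamma$ acts on $M_\infty$. By
(R4) and Cebotarev's theorem, every $g\in\Gamma$ is killed on $M_\infty$ by its characteristic
polynomial on $V(r_\infty)$.

Choose a minimal prime $\mathfrak p$ of $C$ such that the corresponding component lies in the support
of $M_\infty$. Put $B=(C/\mathfrak p)[[\xi,a,a']]$ and $\kappa=\mathrm{Frac}\,B$, a field of
characteristic zero. Localize and complete at the kernel of $A_0^C\to B$. Over $\kappa$ the matrices
$a$ and $a'$ have maximal rank, so $A^C$ becomes the ring $\Lambda$. The module $M_\infty$ becomes a
nonzero maximal Cohen--Macaulay $\Lambda_0$-module $M$. The kernel of $A^C\to R_\infty\otimes C$
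becomes a graded ideal of the domain $\Lambda$ which is zero in degree $0$, so it vanishes. Thus
$r_\infty$ gives a graded representation $r$ of $\Gamma$ over $\Lambda$.

\smallskip\noindent\textit{Second step: the monodromy group.}
The ring $B$ is a quotient of the image of $R_{\infty,0}$ in $\mathrm{End}(M_\infty)$, so it is
finite over $S_\infty$. By lemma \ref{lem-components}, the kernel of $S_\infty\to B$ has height
$2e-1<t$. The $t$ Taylor--Wiles places give $t$ elements of $\Gamma$, made of generators of tame
inertia, whose eigenvalues are the standard generators of $\Z_l^{2nt}$. If each of these elements had
a multiplicative relation among its eigenvalues in $B$, the kernel would have height at least $t$. So
one of them, say $\tau$, has $2n$ multiplicatively independent eigenvalues in $\kappa$. The same then
holds at every prime of $\Lambda_0$.

Let $\q$ be a non-maximal prime of $\Lambda_0$. Some $b_ic_{i'}$ is a unit at $\q$, so $r$ specializes
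to a representation $r_\q$ over an algebraic closure of the residue field. The Zariski closure of
$r_\q(\Gamma)$ contains a maximal torus of $GL_{2n}$, because of $\tau$. Its component group is
therefore a subquotient of $\mathfrak S_{2n}$, and its identity component contains all $(2n)!$-th
powers. The first assertion of lemma \ref{lem-traces} passes to the limit, since the residual algebras
there have bounded dimension. So the identity component acts irreducibly. As it contains a maximal
torus, it is $GL_{2n}$.

The Taylor--Wiles places lie above distinct completely split primes. Hence $\gamma^{-1}\tau\gamma$
acts trivially on $r^{\gamma'}$ for $\gamma'\ne\gamma$, and on $\epsilon$, where $\gamma$ and $\gamma'$
are among the elements of (R4). The normal subgroup that it generates is Zariski dense in the factor
$GL_{2n}$ of $r_\q^\gamma$. The closure of $\Gamma$ acting on $V(r_\q)$ is thus the image of
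$GL_{2n}^d$ in $\bigotimes\wedge^n$, an irreducible minuscule representation.

\smallskip\noindent\textit{Third step: the contradiction.}
The graded free module $V(r)$ has a basis $(v_\alpha)$ whose weights $|\alpha|$ take all the values
$0,1,\dots,nd=2e$. The group $\Gamma$ acts through its algebra of endomorphisms of degree zero,
$$\EC=\bigoplus_{\alpha,\alpha'}\Lambda_{|\alpha|-|\alpha'|}\,E_{\alpha\alpha'}.$$
Apply lemma \ref{lem-isotypic} at $\q=0$. It shows that the generic fibre of $M$ is a sum of copies of
that of $V(r)$. So $\EC$ acts on this generic fibre, extending the action of $\Gamma$.

At a prime $\q$ of height one, $\EC_\q$ is a full matrix algebra. By the second step, Burnside's
theorem and Nakayama's lemma, it is generated by $\Gamma$. So it preserves $M_\q$. As $M$ is
reflexive, it is the intersection of the $M_\q$, and $\EC$ preserves $M$.

Choose $\alpha_j$ of weight $j$ for $0\le j\le2e-1$. The modules $M_j=E_{\alpha_j\alpha_j}M$ are
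nonzero direct summands of $M$. The maps $b_iE_{\alpha_{j+1}\alpha_j}$ and
$c_iE_{\alpha_j\alpha_{j+1}}$ satisfy the hypotheses of lemma \ref{lem-koszul}, which is a
contradiction.
\end{proof}

Theorem A follows from theorem \ref{thm-congruence}, theorem \ref{thm-boundary} and
proposition \ref{prop-boundary}(b). \qed

\section{Fermat's equation}\label{s-fermat}

Let $K$ be as in theorem B, and let $\P$ be its prime above $2$. The residue field of $\P$ is $\F_2$,
so $\mathrm{Gal}(K/\Q)$ is a $2$-group. Note also that $\zeta_5\notin K$.

\begin{lemma}\label{lem-modular}
Outside a finite set of $j$-invariants, every elliptic curve $E/K$ with full rational $2$-torsion is
modular.
\end{lemma}

\rem For imaginary quadratic $K$, the modularity of all elliptic curves is announced in \cite{OAI}.
We do not need it.

\begin{proof}
By \cite[\S6]{CN}, $E$ is modular if, for $p=3$ or $5$, the module $E[p]$ is decomposed generic and is
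absolutely irreducible over $K(\zeta_p)$. This holds whenever the image contains $SL_2(\F_p)$. It is
enough to find an element of $G_{K(\zeta_p)}$ with distinct eigenvalues in all conjugates of $E[p]$.
For $p=5$ argue as in lemma \ref{lem-image}(c). For $p=3$, let $G$ be the Galois group over $\Q$ of the
Galois closure of the field cut out by the projective representation. The elements of $G$ which fix $K$
and lie in the Klein subgroup of $PGL_2(\F_3)$ for every conjugate form a nontrivial normal
$2$-subgroup. It contains an element $\neq1$ which is central in a Sylow $2$-subgroup. This Sylow
subgroup surjects onto $\mathrm{Gal}(K/\Q)$, so the element is nontrivial in every conjugate.

The remaining curves give $K$-points on finitely many covers of $X(2)$, attached to a pair of maximal
subgroups of $PSL_2(\F_5)$ and $PSL_2(\F_3)$. The cover of level $5$ has degree $5$, $6$ or $10$, and
monodromy of order $5$ at the three cusps. By Riemann--Hurwitz its genus is $2$, $1$ or $3$. The further
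cover of level $3$ is ramified at the cusps, so it has genus at least $2$. We conclude by Faltings'
theorem.
\end{proof}

\begin{proof}[Proof of theorem B]
Suppose that there are nontrivial solutions for infinitely many $l$. In what follows $l$ is large.

\smallskip\noindent\textit{The Frey curve.}
As $\OC_K[1/2]$ has odd class number, the ideal $(a,b,c)^l$ of this ring is the product of a principal
ideal $(\gamma)$ and a square. Put
$$E_l:\ y^2=x(x-a^l/\gamma)(x+b^l/\gamma),\qquad\rb_l=E_l[l]^\vee.$$
At odd primes $E_l$ is semistable, and the valuation of its minimal discriminant is divisible by $l$.
So $\rb_l$ is unramified outside $2l$, and $E_l[l]$ is finite flat at $l$. Since $\OC_K/\P=\F_2$,
exactly one of $a,b,c$ has larger valuation at $\P$ than the other two, say by $m\ge1$. Then
$v_\P(j)=8v_\P(2)-2lm$ is negative and prime to $l$. Thus $E_l$ is at $\P$ a quadratic twist of a Tate
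curve, and the image of $\rb_l$ contains an element of order $l$. By lemma \ref{lem-modular}, $E_l$ is
modular, and it has no complex multiplication.

Moreover $E_l[l]$ is irreducible, by the usual argument, cf.\ \cite{SS}. Otherwise one of its two
characters $\lambda$ has $\lambda^2$ trivial at $\P$ and unramified outside $l$. By Raynaud's theorem,
$\lambda$ is given on inertia at $l$ by exponents $s_\tau\in\{0,1\}$. Write $\P^h=(\alpha)$, where $h$
is the class number of $K$. Reciprocity gives $\prod_\tau\tau(\alpha)^{2s_\tau}\equiv1$ modulo a prime
above $l$. Unless all $s_\tau$ vanish, this product is a non-unit belonging to a fixed finite set, so
$l$ is bounded. Hence $\lambda^2$ is everywhere unramified. Then $E_l$, or an isogenous curve, has a
point of order $l$ over an extension of degree at most $2h$, against Merel's theorem. We deduce that
the image of $\rb_l$ contains $SL_2(\F_l)$.

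\smallskip\noindent\textit{Lowering the level.}
Let $F$ be the compositum of $K(i,\sqrt{-7},\sqrt2)$ with a solvable totally real Galois field whose
completion at $2$ contains all quadratic extensions of $K_\P$. \textit{This field does not depend on
$l$.} We have $F=F^+(i)=F^+(\sqrt{-7})$ and $F^+\supset\Q(\sqrt2,\sqrt7)$. So (H1) holds, and the places
of $F^+$ above $2$ split in $F$. Let $S_0$ be the set of these places. The curve $E_l$ is semistable
over $F$. By \cite{Va}, the base change to $F$ of its automorphic representation has Iwahori-fixed
vectors at $l$. So (H2)--(H4) hold, and by theorem A the restriction of $\rb_l$ to $G_F$ has level
$I_0(S_0)$.

The integral cohomology in this fixed level is finitely generated, so it has no $l$-torsion for large
$l$. The system of eigenvalues therefore lifts to characteristic zero, and the lift is cuspidal as
$\rb_l$ is irreducible. There are only finitely many cusp forms of this level and weight. So one of
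them is congruent to $\rb_l|_{G_F}$ for infinitely many $l$.

This form descends to $K$, along a tower of cyclic extensions of prime degree. Indeed, at each step its
Hecke eigenvalues at conjugate primes are congruent modulo infinitely many primes, hence equal. So it
descends, by cyclic base change. The reduction of the descent differs from $\rb_l$ by a character of
the cyclic group, and after twisting they agree for infinitely many $l$. We obtain a cuspidal
representation $\pi$ of $GL_2(\A_K)$ of weight $0$ which is congruent to $\rb_l$ for infinitely many $l$.

\smallskip\noindent\textit{The $2$-adic representation of $\pi$.}
By \cite{Va}, the semisimplified local parameter of $\pi$ at a place prime to $l$ reduces to that of
$\rb_l$. Letting $l$ vary, we obtain the following.
\begin{itemize}
\item At an odd prime $\q$ the semisimplified parameter is unramified. The base change of $\pi_\q$ to
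$F$ is unramified, so $\pi_\q$ is itself unramified.
\item The characteristic polynomial of Frobenius at $\q$ is $X^2-a_\q X+\mathrm N\q$, where $a_\q$ is an
even integer. Indeed the traces of the $\rb_l$ are reductions of bounded even integers, since $E_l$ has
full $2$-torsion.
\item At $\P$ the semisimplified parameter is $\delta\oplus\delta\epsilon^{-1}$, where $\delta^2=1$.
\end{itemize}
Let $r$ be the $2$-adic representation of $\pi$. It is unramified outside $\P$, and its residual
characteristic polynomials are all $(X-1)^2$. So its image is a pro-$2$ group. This image equals that of
the decomposition group at $\P$. Otherwise the latter would lie in a subgroup of index two, and $K$ would
have an unramified quadratic extension in which $\P$ splits. This is excluded by the hypothesis on
$\OC_K[1/2]$.

By the main theorem of \cite{AHTW}, $r$ is de Rham at $\P$ with Hodge--Tate weights $0$ and $1$, and its
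semisimplified Weil--Deligne representation is that of $\pi_\P$. The line of slope $0$ is then a weakly
admissible subobject. So the decomposition group, and hence all of $G_K$, acts on a line of $r$ through a
character of order at most $2$. The Frobenius eigenvalues at $\q$ are thus $\pm(1,\mathrm N\q)$. This
makes the unramified representation $\pi_\q$ one-dimensional, whereas the local components of a cuspidal
representation are generic.
\end{proof}

\begin{thebibliography}{BLGHT}
\small
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton,
P. Scholze, R. Taylor, J. Thorne, Potential automorphy over CM fields, Ann. of Math. 197 (2023).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, Local-global compatibility of
automorphic Galois representations over CM fields at $p$, arXiv:2607.11763.
\bibitem[ANT]{ANT} P. Allen, J. Newton, J. Thorne, Automorphy lifting for residually reducible $l$-adic
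Galois representations, II, Compos. Math. 156 (2020).
\bibitem[BC]{BC} J. Bella\"iche, G. Chenevier, Families of Galois representations and Selmer groups,
Ast\'erisque 324 (2009).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change
of weight, Ann. of Math. 179 (2014).
\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, A family of Calabi--Yau
varieties and potential automorphy II, Publ. RIMS 47 (2011).
\bibitem[BLR]{BLR} N. Boston, H. Lenstra, K. Ribet, Quotients of group rings arising from
two-dimensional representations, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[Bo]{Bo} P. Boyer, Level lowering: a Mazur principle in higher dimension, arXiv:1908.07073.
\bibitem[Ca]{Ca} A. Caraiani, Monodromy and local-global compatibility for $l=p$, Algebra Number Theory
8 (2014).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic
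mod $l$ Galois representations, Publ. Math. IH\'ES 108 (2008).
\bibitem[CN]{CN} A. Caraiani, J. Newton, On the modularity of elliptic curves over imaginary quadratic
fields, arXiv:2301.10509.
\bibitem[CS]{CS} A. Caraiani, P. Scholze, On the generic part of the cohomology of non-compact unitary
Shimura varieties, Ann. of Math. 199 (2024).
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, Igusa stacks and the cohomology of
Shimura varieties II, arXiv:2603.24921.
\bibitem[FKS]{FKS} N. Freitas, A. Kraus, S. Siksek, Class field theory, Diophantine analysis and the
asymptotic Fermat's Last Theorem, Adv. Math. 363 (2020).
\bibitem[FS]{FS} N. Freitas, S. Siksek, The asymptotic Fermat's Last Theorem for five-sixths of real
quadratic fields, Compos. Math. 151 (2015).
\bibitem[Fu]{Fu} H. Fu, Level lowering for $GU(1,2)$, arXiv:2211.06673.
\bibitem[Ge]{Ge} D. Geraghty, Modularity lifting theorems for ordinary Galois representations, Math.
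Ann. 373 (2019).
\bibitem[He]{He} D. Helm, Mazur's principle for $U(2,1)$ Shimura varieties, arXiv:math/0606731.
\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, On the rigid cohomology of certain
Shimura varieties, Res. Math. Sci. 3 (2016).
\bibitem[Ki]{Ki} M. Kisin, Crystalline representations and $F$-crystals, Progr. Math. 253 (2006).
\bibitem[KW]{KW} C. Khare, J.-P. Wintenberger, Serre's modularity conjecture II, Invent. Math. 178
(2009).
\bibitem[La]{La} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in: On the stabilization
of the trace formula, Int. Press (2011).
\bibitem[Lee]{Lee} S. Y. Lee, Semisimplicity of \'etale cohomology of certain Shimura varieties,
arXiv:2206.07283.
\bibitem[Ma]{Ma} J. Manning, Patching and multiplicity $2^k$ for Shimura curves, Algebra Number Theory
15 (2021).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, Eichler--Shimura relations and semisimplicity of \'etale cohomology of
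quaternionic Shimura varieties, Ann. Sci. \'ENS 51 (2018).
\bibitem[OAI]{OAI} OpenAI, Modularity of elliptic curves over imaginary quadratic fields, preprint
(2026), github.com/openai/math.
\bibitem[Ri]{Ri} K. Ribet, On modular representations of $\mathrm{Gal}(\overline\Q/\Q)$ arising from
modular forms, Invent. Math. 100 (1990).
\bibitem[Sc]{Sc} P. Scholze, On torsion in the cohomology of locally symmetric varieties, Ann. of Math.
182 (2015).
\bibitem[Sc2]{Sc2} P. Scholze, On the $p$-adic cohomology of the Lubin--Tate tower, Ann. Sci. \'ENS 51
(2018).
\bibitem[Sh]{Sh} S. W. Shin, On the cohomological base change for unitary similitude groups, appendix to
a paper of W. Goldring, Compos. Math. 150 (2014).
\bibitem[SS]{SS} M. H. \c Seng\"un, S. Siksek, On the asymptotic Fermat's Last Theorem over number
fields, Comment. Math. Helv. 93 (2018).
\bibitem[St]{St} R. Stanley, Linear Diophantine equations and local cohomology, Invent. Math. 68 (1982).
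\bibitem[SW]{SW} C. Skinner, A. Wiles, Residually reducible representations and modular forms, Publ.
Math. IH\'ES 89 (1999).
\bibitem[Ta]{Ta} R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois
representations II, Publ. Math. IH\'ES 108 (2008).
\bibitem[Th]{Th} J. Thorne, Automorphy lifting for residually reducible $l$-adic Galois
representations, J. Amer. Math. Soc. 28 (2015).
\bibitem[Tu]{Tu} G. \c Turca\c s, On Fermat's equation over some quadratic imaginary number fields, Res.
Number Theory 4 (2018).
\bibitem[Va]{Va} I. Varma, Local-global compatibility for regular algebraic cuspidal automorphic
representations when $\ell\ne p$, Forum Math. Sigma 12 (2024).
\end{thebibliography}

\end{document}
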